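\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}

\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Lg}{\mathcal{L}_g}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title[Prescribed metric and mean curvature]{The Einstein constraint equations with prescribed metric and mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Einstein constraint equations in dimensions $n\ge3$ when the whole metric, the mean curvature and the matter fields are prescribed. On a closed manifold there is an explicit critical value of the cosmological constant below which there are infinitely many smooth solutions and above which there are none. The mean curvature is arbitrary and conformal Killing fields are allowed. We also show that every Riemannian manifold whose scalar curvature is bounded from below is a constant mean curvature Cauchy hypersurface of a vacuum spacetime, and that the lower bound cannot be dropped. The main step is a smooth convex integration theorem, by which every smooth positive function is the norm of a smooth transverse-traceless tensor.
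\end{abstract}

\maketitle

\section{Statement of the results.}

Throughout, $(M,g)$ is a smooth connected Riemannian manifold without boundary, of dimension $n\ge3$. This paper deals with the constraint equations
\begin{equation}\label{C}\tag{$C_\Lambda$}
\begin{cases}
R(g)+(\tr K)^2-|K|^2=2\Lambda+2\rho,\\
\dv K-d(\tr K)=J,
\end{cases}
\end{equation}
where $R(g)$ is the scalar curvature, $K$ is a symmetric $2$-tensor field, $\Lambda$ is a real number, $\rho$ is a smooth function and $J$ is a smooth $1$-form. We regard $g$, $\rho$, $J$ and the mean curvature $\tau=\tr K$ as given. The only unknown is then the trace-free part of $K$.

\medskip

System \eqref{C} consists of the Gauss and Codazzi equations of a spacelike hypersurface, with second fundamental form $K$, in a solution of the Einstein equations with cosmological constant $\Lambda$. The vacuum case is $\rho=0$, $J=0$. A scalar field $\psi$ with normal derivative $\pi$ and potential $V$ gives $2\rho=\pi^2+|\nabla\psi|^2+2V(\psi)$ and $J=-\pi\,d\psi$. In both cases every smooth solution of \eqref{C} is induced on a Cauchy hypersurface of a smooth globally hyperbolic solution of the Einstein equations, see Choquet-Bruhat--Geroch \cite{CBG} and Ringstr\"om \cite{Rin}.

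Solutions are usually produced by the conformal method. Let
\[(\Lg X)_{ij}=\nabla_iX_j+\nabla_jX_i-\tfrac2n(\dv X)g_{ij},\]
and call a symmetric $2$-tensor field transverse-traceless (TT) if its trace and its divergence vanish. In vacuum one chooses $\tau$ and a TT tensor $U$, and solves for $\vp>0$ and $W$ the system
\begin{equation}\label{conf}
\begin{cases}
\frac{4(n-1)}{n-2}\triangle_g\vp+R(g)\vp=\left(2\Lambda-\frac{n-1}{n}\tau^2\right)\vp^{2^*-1}+|U+\Lg W|^2\vp^{-2^*-1},\\[2pt]
\dv\Lg W=\frac{n-1}{n}\vp^{2^*}d\tau,
\end{cases}
\end{equation}
where $\triangle_g=-\dv\nabla$ and $2^*=\frac{2n}{n-2}$. The physical metric is $\vp^{4/(n-2)}g$. For constant mean curvature (CMC) and $\Lambda=0$ the system was solved by Isenberg \cite{Ise}. For constant $\tau$ with $\frac{n-1}{n}\tau^2<2\Lambda$ and $g$ of positive Yamabe type, existence results are due to Hebey--Pacard--Pollack \cite{HPP}. In that setting Premoselli \cite{Pre} proved, for $3\le n\le5$, that there are at least two solutions, exactly one, or none, according as the amplitude of $U\not\equiv0$ is below, at, or above a critical value. Far from the CMC case there are existence results for small $U$ and positive Yamabe type (Holst--Nagy--Tsogtgerel \cite{HNT}, Maxwell \cite{Max}) and a sufficient criterion when $\tau$ does not vanish (Dahl--Gicquaud--Humbert \cite{DGH}). Both existence and uniqueness can fail (Nguyen \cite{Ngu}). We refer to \cite{DHKM,GG} for recent accounts.

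In all these works the physical metric is an output, and they leave open which metrics and mean curvatures occur in initial data sets. This is the question we answer. Writing $K=A+\frac{\tau}{n}g$, system \eqref{C} becomes
\begin{equation}\label{red}
\dv A=Y,\qquad |A|^2=F-2\Lambda,
\end{equation}
where
\[F=R(g)+\frac{n-1}{n}\tau^2-2\rho,\qquad Y=\frac{n-1}{n}d\tau+J.\]
When $M$ is closed we define
\begin{equation}\label{star}
\Lambda_\star=\inf_{N,X}\ \frac{1}{2\int_MN\,dv_g}\int_M\left(NF+2Y(X)+\frac{|\Lg X|^2}{4N}\right)dv_g,
\end{equation}
the infimum being taken over smooth positive functions $N$ and smooth vector fields $X$. Our main result is the following.

\begin{theo}\label{Th1}
Let $(M,g)$ be closed, of dimension $n\ge3$, and let $\tau$, $\rho$ and $J$ be smooth and otherwise arbitrary. Then $\Lambda_\star>-\infty$ if and only if $\int_MY(X)\,dv_g=0$ for every conformal Killing field $X$. Among smooth tensors $K$ with $\tr K=\tau$, system \eqref{C} has:
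\begin{itemize}
\item infinitely many solutions, no two of them related by an isometry, if $\Lambda<\Lambda_\star$,
\item no solution if $\Lambda>\Lambda_\star$,
\item exactly one solution if $\Lambda=\Lambda_\star$ and the infimum in \eqref{star} is attained.
\end{itemize}
Moreover, if $\Lambda<\Lambda_\star$, the weak-$*$ closure in $L^\infty$ of the set of smooth solutions consists of all the tensors $A+\frac\tau ng$ such that $A\in L^\infty$ is trace-free, $\dv A=Y$ in the sense of distributions, and $|A|^2\le F-2\Lambda$ almost everywhere.
\end{theo}

Thus the threshold picture of \cite{Pre} has a counterpart for the fully coupled constraints, in all dimensions, once the metric is prescribed in place of the TT tensor. The function $\tau$ may change sign and have a large gradient, and no assumption is made on the Yamabe type or on the symmetries of $g$. The only case that Theorem \ref{Th1} leaves undecided is $\Lambda=\Lambda_\star$ when the infimum is not attained.

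In the CMC vacuum case the criterion is pointwise, and compactness is not needed.

\begin{theo}\label{Th2}
Let $(M,g)$ be any Riemannian manifold of dimension $n\ge3$, possibly noncompact or incomplete, and let $\tau,\Lambda\in\RR$. Then $(M,g)$ is isometric to a Cauchy hypersurface with constant mean curvature $\tau$ and no umbilic point, in a smooth vacuum spacetime with cosmological constant $\Lambda$, if and only if
\begin{equation}\label{point}
R(g)+\frac{n-1}{n}\tau^2>2\Lambda\quad\text{in }M.
\end{equation}
In particular:
\begin{itemize}
\item if $R(g)$ is bounded from below then, for every $\Lambda$, $(M,g)$ is a CMC Cauchy hypersurface of a vacuum spacetime with cosmological constant $\Lambda$,
\item if $R(g)>0$ then $(M,g)$ is a maximal Cauchy hypersurface of a Ricci-flat spacetime.
\end{itemize}
The lower bound on $R(g)$ cannot be dropped: for every $n\ge3$ there is a complete Riemannian $n$-manifold which has no isometric immersion into a Ricci-flat Lorentzian $(n+1)$-manifold.
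\end{theo}

The earlier results with prescribed metric that we know of are local or perturbative, and leave the mean curvature free. The Campbell--Magaard theorem embeds a small neighbourhood of a point of an analytic manifold as a hypersurface of an Einstein manifold, see Dahia--Romero \cite{DR}. Avalos--Dahia--Romero \cite{ADR}, who study embeddings of Lorentzian metrics, single out global non-analytic Ricci-flat embeddings in codimension one as an open problem. Theorem \ref{Th2} answers the version of that problem for spacelike hypersurfaces. In the thin sandwich problem, Bartnik--Fodor \cite{BF} and Avalos--Dahia--Romero--Lira \cite{ADRL} solve \eqref{C} for metrics close to that of a nondegenerate reference solution with $R(g)<2\Lambda+2\rho$. The functional in \eqref{star} is an analogue, at fixed mean curvature, of the thin sandwich action studied by Belasco--Ohanian \cite{BO}.

\medskip

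Both theorems come from a result on TT tensors, Theorem \ref{ThTT}, which is stated in section \ref{secTT}. Section \ref{secprel} collects the linear facts that we need. In section \ref{seccorr} we construct TT tensors which increase the norm of a given tensor by a given amount, up to an error of arbitrarily high order. This construction is iterated in section \ref{seciter} to prove Theorem \ref{ThTT}. Theorems \ref{Th1} and \ref{Th2} are proved in section \ref{secfinal}.

\section{Transverse-traceless tensors with prescribed norm.}\label{secTT}

Let $E$ be the bundle of trace-free symmetric $2$-tensors on $M$.

\begin{theo}\label{ThTT}
Let $(M,g)$ be any Riemannian manifold of dimension $n\ge3$. Let $A$ be a smooth section of $E$ and let $a$ be a smooth function with $a>|A|^2$ in $M$. Then for every $\ve>0$ there is a smooth TT tensor $\sigma$ such that
\[|A+\sigma|^2=a\quad\text{in }M,\]
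and such that $\left|\int_M\langle\sigma,\Psi\rangle dv_g\right|\le\ve\|\Psi\|_{C^1}$ for every compactly supported smooth section $\Psi$ of $E$.
\end{theo}

Taking $A=0$, every smooth positive function is the norm of a smooth TT tensor. Hence the coefficient of the negative power in the Lichnerowicz equation, which is treated as a free function in \cite{HPP,Pre}, can be any positive function already for CMC vacuum data. For the coupled system we obtain the following.

\begin{corol}
Assume that a smooth pair $(\vp,W)$, with $\vp>0$, solves the second equation of \eqref{conf} and is a strict supersolution of the first one. Then there is a smooth TT tensor $U'$ such that $(\vp,W)$ solves \eqref{conf} with $U'$ in place of $U$.
\end{corol}

\begin{proof}
The first equation becomes exact when $|U+\Lg W|^2$ is replaced by a suitable smooth function $a>|U+\Lg W|^2$. Apply Theorem \ref{ThTT} with $A=U+\Lg W$ and let $U'=U+\sigma$.
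\end{proof}

The proof of Theorem \ref{ThTT} is by convex integration, in the tradition of Nash \cite{Nash}, Kuiper \cite{Kui}, Gromov \cite{Gro} and De Lellis--Sz\'ekelyhidi \cite{DLS}. That method normally gives solutions of low regularity, and the difficulty here is to get smooth ones. In dimension $3$ every symmetric matrix is a multiple of the metric on some plane, so that the linearization of $\sigma\mapsto|A+\sigma|^2$ on TT tensors is nowhere elliptic.

The closest work is that of Sz\'ekelyhidi--Ziener \cite{SZ}. They construct divergence-free unit vector fields in Euclidean domains of dimension $3$ by finitely many corrugations, and then remove the remaining error by a Newton-type iteration. We do not invert the linearized equation. We use instead that, in each direction, TT waves have at least two polarizations while there is only one nonlinear equation. This allows a corrugation to be corrected to any order $m$ while the frequency is raised to a power which does not depend on $m$. Letting $m$ tend slowly to infinity along the iteration gives convergence in $C^\infty$. Inner iterations which improve the error of a corrugation go back to K\"all\'en \cite{Kal}, see also Cao--Hirsch--Inauen \cite{CHI}, and our linear correctors are the usual ones of geometric optics. High-frequency solutions of the constraints in which the metric oscillates were constructed by Touati \cite{Tou} and, for $K=0$, by Wan \cite{Wan}. Here the metric is not changed at all.

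\section{The divergence operator on trace-free tensors.}\label{secprel}

Vectors and covectors are identified by $g$. For $\xi\in T_x^*M\setminus\{0\}$ let
\[P_\xi=\{T\in E_x:\ T(\xi,\cdot)=0\}.\]
This is the space of trace-free symmetric tensors on $\xi^\perp$, so it has dimension $\frac{n(n-1)}2-1\ge2$. For $\eta\in T_x^*M$ let
\[Q_\xi\eta=\frac{\xi\otimes\eta+\eta\otimes\xi}{|\xi|^2}-\frac{\langle\xi,\eta\rangle}{(n-1)|\xi|^2}\left((n-2)\frac{\xi\otimes\xi}{|\xi|^2}+g\right).\]
Then $Q_\xi\eta\in E_x$ and $(Q_\xi\eta)(\xi,\cdot)=\eta$.

A \emph{polarization} is a quadruple $(\mathcal U,\phi,e_1,e_2)$, where $\mathcal U$ is an open subset of the total space of $E$, $\phi\in C^\infty(M)$, and $e_1,e_2:\mathcal U\to E$ are smooth fibre-preserving maps. We require, for every $T\in\mathcal U\cap E_x$, that $d\phi(x)\ne0$, that $e_1(T),e_2(T)$ be orthonormal elements of $P_{d\phi(x)}$, and that
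\begin{equation}\label{pol}
\langle T,e_1(T)\rangle>0,\qquad\langle T,e_2(T)\rangle=0.
\end{equation}

\begin{lemma}\label{lempol}
The spaces $P_\xi$ span $E_x$, and every $T_0\in E_x\setminus\{0\}$ lies in the domain $\mathcal U$ of a polarization.
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_n$ be an orthonormal eigenbasis of $T_0$. Since $T_0$ is trace-free and nonzero, we may assume that the first two eigenvalues differ. Then $\xi_1\otimes\xi_1-\xi_2\otimes\xi_2$ belongs to $P_{\xi_3}$ and is not orthogonal to $T_0$. This proves the first claim. Choose $\phi$ with $d\phi(x)=\xi_3$. For $T$ near $T_0$, let $e_1(T)$ be the normalized orthogonal projection of $T$ on $P_{d\phi}$. As $P_{d\phi}$ has rank at least $2$, the Gram--Schmidt process gives a smooth unit $e_2(T)\in P_{d\phi}$ orthogonal to $e_1(T)$, and \eqref{pol} holds.
\end{proof}

We next solve the divergence equation with control of the support. Results of this kind are due to Delay \cite{Del}, and we include a proof of the version we need. It relies on the following known facts. If $\Omega$ is a compact smooth domain and $n\ge3$, the Korn inequality $\|X\|_{H^1}\le C(\|\Lg X\|_{L^2}+\|X\|_{L^2})$ holds in $\Omega$, see Dain \cite{Dain}. The Neumann problem
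\begin{equation}\label{neu}
\dv\Lg X=f\ \text{ in }\Omega,\qquad\Lg X(\mathbf n,\cdot)=0\ \text{ on }\partial\Omega,
\end{equation}
with $\mathbf n$ the unit normal, is a self-adjoint elliptic boundary value problem, see also Maxwell \cite{MaxAH}. Its kernel consists of the conformal Killing fields of $\Omega$, it is solvable exactly when $f$ is orthogonal to this kernel, and the usual $W^{k,p}$ estimates hold.

\begin{lemma}\label{lemdiv}
Let $S,S'$ be compact subsets of $M$ with $S\subset\operatorname{int}S'$. For every smooth section $w$ of $E$ supported in $S$ there is a smooth section $z$ of $E$ supported in $S'$ such that
\[\dv z=\dv w\quad\text{and}\quad\|z\|_{C^k}\le C_k\|\dv w\|_{C^k}\ \text{ for all }k\ge0.\]
The constants $C_k$ do not depend on $w$.
\end{lemma}

\begin{proof}
Let $h$ be smooth, equal to $1$ on $S$ and supported in $\operatorname{int}S'$. Let $I\subset(0,1)$ be a nontrivial compact interval of regular values of $h$, and let $\Omega_t=\{h\ge t\}$ for $t\in I$. The boundary of $\Omega_t$ is empty if $S=M$. Since $w$ is supported in the interior of $\Omega_t$, the form $f=\dv w$ is orthogonal to the conformal Killing fields of $\Omega_t$. So \eqref{neu} has a solution $X_t$ in $\Omega_t$.

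A flow identifies the $\Omega_t$ with a fixed domain, and turns \eqref{neu} into a smooth family of Fredholm operators $\mathcal P_t$ between fixed Sobolev spaces. Let $t_0$ minimize $\dim\ker\mathcal P_t$. After shrinking $I$ around $t_0$, the $L^2$-orthogonal space of $\ker\mathcal P_{t_0}$ is a complement of $\ker\mathcal P_t$ for all $t\in I$. We take $X_t$ in this complement. The restriction of $\mathcal P_t$ to it has left inverses which, locally in $t$, depend smoothly on $t$. Hence $X_t$ is smooth in $t$ and, on the fixed domain, $\|\partial_t^jX_t\|_{W^{k+2,p}}\le C\|f\|_{C^{k+j}}$. Taking $p>n$, the field $G(t,x)=\Lg X_t(x)$ is smooth on $\{t\in I,\ h(x)\ge t\}$ and $\|G\|_{C^k}\le C_k\|f\|_{C^k}$.

By the boundary condition, the extension of $\Lg X_t$ by zero has distributional divergence $f$ in $M$. We average these extensions against a function $\vartheta\in C_c^\infty(\operatorname{int}I)$ of integral $1$:
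\[z(x)=\int_{-\infty}^{h(x)}\vartheta(t)\,G(t,x)\,dt.\]
Then $\dv z=f$, and the formula shows that $z$ is smooth, is supported in $S'$ and satisfies the estimates.
\end{proof}

From now on $(S_l)_{l\ge1}$ is an exhaustion of $M$ by compact sets with $S_l\subset\operatorname{int}S_{l+1}$. If $M$ is closed we take $S_l=M$.

\begin{lemma}\label{lemzero}
Let $A$ be a smooth section of $E$ and let $\gamma$ be a continuous positive function. There is a smooth TT tensor $\sigma$ with $|\sigma|\le\gamma$ such that $A+\sigma$ vanishes nowhere.
\end{lemma}

\begin{proof}
Let $x\in M$, $\xi\in T_x^*M\setminus\{0\}$ and $T\in P_\xi$. Choose $\phi$ with $\phi(x)=0$ and $d\phi(x)=\xi$, and extend $T$ to a section of $P_{d\phi}$ supported near $x$. The tensor
\[w=T\cos(\lambda\phi)-\lambda^{-1}Q_{d\phi}(\dv T)\sin(\lambda\phi)\]
satisfies $\|\dv w\|_{C^0}=O(\lambda^{-1})$. With $z$ from Lemma \ref{lemdiv}, $w-z$ is a compactly supported TT tensor whose value at $x$ is $T+O(\lambda^{-1})$. By Lemma \ref{lempol}, the values at $x$ of compactly supported smooth TT tensors therefore fill $E_x$.

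For each $l$, finitely many such tensors $\sigma_i$ span the fibres of $E$ over a neighbourhood of $S_l$. By Sard's theorem, for almost every choice of real coefficients $y_i$, the section $A+\sum y_i\sigma_i$ is transverse to the zero section there. It then has no zero in $S_l$, because $E$ has rank $\frac{n(n+1)}2-1>n$.

Starting from $A^0=A$, we can thus define $A^l=A^{l-1}+\sigma^l$ with no zero in $S_l$, where the compactly supported TT tensor $\sigma^l$ is as small as we like. We require that $\|\sigma^l\|_{C^l}\le2^{-l}$, that $|\sigma^l|\le2^{-l}\gamma$ and, if $l\ge2$, that $|\sigma^l|\le2^{-l}|A^{l-1}|$ on $S_{l-1}$. Then $\sigma=\sum\sigma^l$ has the desired properties.
\end{proof}

\section{Corrugations of arbitrary order.}\label{seccorr}

\subsection{Notation.}
All the estimates in this section take place in a fixed compact subset of $M$. Let $\nu\ge1$ and let $\omega\ge0$ be a function. Let $T$ be a smooth tensor field, possibly depending on an additional variable $\theta\in\RR/2\pi\mathbb Z$. We write $T=O_\nu(\omega)$ on a set $Z$ if
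\[|\nabla^k\partial_\theta^jT|\le C_{k,j}\,\nu^k\omega\quad\text{at every point of $Z$, for all }k,j\ge0.\]
In each statement below, the constants in the conclusion and the meaning of ``large'' depend only on the objects declared to be fixed, on the integer $m$, and on the constants in the hypotheses. They do not depend on the frequency.

The Leibniz and chain rules give the following rules.
\begin{itemize}
\item $O_\nu(\omega)O_\nu(\omega')=O_\nu(\omega\omega')$ and $\nabla O_\nu(\omega)=O_\nu(\nu\omega)$.
\item If $T=O_\nu(1)$ stays in a fixed compact subset of the domain of a fixed smooth map, then the image of $T$ by this map is $O_\nu(1)$.
\item If $b>0$ and $b=O_\nu(b)$, then $\sqrt b=O_\nu(\sqrt b)$ and $\nabla\log b=O_\nu(\nu)$.
\item If $T=O_\nu(\omega)$, $\phi$ is fixed and $\lambda\ge\nu$, then $T(\cdot,\lambda\phi)=O_\lambda(\omega)$.
\end{itemize}

We say that a smooth function $b$ is \emph{$\nu$-tempered} if $0\le b\le C$ and $b=O_\nu(b+\nu^{-j})$ for every $j$, with constants which may depend on $j$. A product of $\nu$-tempered functions is $\nu$-tempered. A $\nu$-tempered function is also $\nu^q$-tempered for any fixed $q\ge1$. Let $\Theta(t)=e^{-1/t}$ for $t>0$ and $\Theta(t)=0$ for $t\le0$.

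\begin{lemma}\label{lemtemp}
Fix an integer $I$ and $c>0$. If $h_1,\dots,h_I$ are $O_\nu(1)$ and $\max_ih_i\ge c$ on $Z$, then the functions $\Theta(h_i)/\sum_j\Theta(h_j)$ are $\nu^2$-tempered on $Z$.
\end{lemma}

\begin{proof}
The inverse of the denominator is $O_\nu(1)$ and is bounded from below, so it is tempered. Where $h_i\le0$ all the derivatives of $\Theta(h_i)$ vanish. Elsewhere $|\nabla^k\Theta(h_i)|\le C_k\nu^kh_i^{-2k}\Theta(h_i)$. If $h_i\ge\nu^{-1/2}$ this is at most $C_k\nu^{2k}\Theta(h_i)$. If $0<h_i<\nu^{-1/2}$ it is at most $C_{k,j}\nu^{k-2j}$ for every $j$.
\end{proof}

\subsection{A single corrugation.}

\begin{lemma}\label{lemstep}
Fix a polarization $(\mathcal U,\phi,e_1,e_2)$ and a compact set $\mathcal K\subset\mathcal U$. There is $b_0>0$, depending only on these, such that the following holds for every integer $m\ge1$ and for $\nu$ large. Let $b\le b_0$ be $\nu$-tempered. Let $A$ be a smooth section of $E$ which, on $\{b>0\}$, is $O_\nu(1)$ and takes its values in $\mathcal K$. Then there is a smooth section $w$ of $E$, compactly supported in $\{b>0\}$, such that
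\begin{gather}
|w|\le3\sqrt b,\qquad w=O_{\nu^2}(\sqrt b),\label{s1}\\
\dv w=O_{\nu^2}(\nu^{-m}),\qquad|A+w|^2-|A|^2-b=O_{\nu^2}(\nu^{-m}),\label{s2}\\
\left|\int_M\langle w,\Psi\rangle dv_g\right|\le C\nu^{-1}\|\Psi\|_{C^1}\quad\text{for all }\Psi.\label{s3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\lambda=\nu^2$, $q=m+1$ and $\eta=\nu^{-2q}$. We first work in the open set $\Omega=\{b>\eta\}$. There $b=O_\nu(b)$, so $\beta=\sqrt b$ satisfies $\beta=O_\nu(\beta)$ and $\nabla\log\beta=O_\nu(\nu)$. We write $\xi=d\phi$, $e_i=e_i(A)$ and $s=\langle A,e_1\rangle$. These are all $O_\nu(1)$. Moreover $|\xi|$ is bounded from below and $s\ge s_0$, where $s_0>0$ depends only on the polarization and on $\mathcal K$.

A \emph{profile} is a smooth section of $E$ over $\Omega$ which depends on $\theta$ and has zero mean in $\theta$. A bar denotes the mean in $\theta$, and $\partial_\theta^{-1}$ denotes the primitive with zero mean. We look for $w$ in the form $\beta W(\cdot,\lambda\phi)$, where $W$ is a profile.

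\medskip
\noindent\emph{Step 1: the divergence.} Let $\mathcal DW=\dv W+W(\nabla\log\beta,\cdot)$, the divergence being taken at fixed $\theta$. Then
\[\dv\big(\beta W(\cdot,\lambda\phi)\big)=\beta\,\big[\lambda\partial_\theta W(\xi,\cdot)+\mathcal DW\big]_{\theta=\lambda\phi}.\]
The linear operator $BW=-\lambda^{-1}Q_\xi\partial_\theta^{-1}\mathcal DW$ maps profiles to profiles and satisfies $\lambda\partial_\theta(BW)(\xi,\cdot)=-\mathcal DW$. If $W=O_\nu(\nu^{-j})$ then $BW=O_\nu(\nu^{-j-1})$. Letting $\mathcal B=\sum_{i=0}^qB^i$, we thus have
\begin{equation}\label{gain}
V=O_\nu(\nu^{-j})\quad\Longrightarrow\quad\mathcal BV-V=O_\nu(\nu^{-j-1}).
\end{equation}
If $V=O_\nu(1)$ is a profile with values in $P_\xi$ and $W=\mathcal BV$, the sum telescopes:
\begin{equation}\label{divW}
\dv\big(\beta W(\cdot,\lambda\phi)\big)=\beta\,(\mathcal DB^qV)(\cdot,\lambda\phi)=O_\lambda(\nu^{1-q}).
\end{equation}
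We only use profiles $V$ of the form
\begin{equation}\label{ansatz}
V=u(x,\theta)\,e_1+v(x)\cos\theta\;e_2,\qquad\overline u=0.
\end{equation}

\medskip
\noindent\emph{Step 2: the leading profile.} For a profile $W$ let $\Phi(W)=(\Phi_1(W),\Phi_2(W))$, where
\[\Phi_1(W)=2\langle A,W\rangle+\beta\left(|W|^2-\overline{|W|^2}\right),\qquad\Phi_2(W)=\overline{|W|^2}-1.\]
The function $\Phi_1(W)$ has zero mean, $\Phi_2(W)$ does not depend on $\theta$, and
\begin{equation}\label{norm}
|A+\beta W|^2-|A|^2-b=\beta\,\Phi_1(W)+\beta^2\,\Phi_2(W).
\end{equation}
For $(t,v)$ near $(0,\sqrt2)$ consider the smooth function
\[\mathsf u(t,v,\theta)=\frac{t\,(1-v^2\cos^2\theta)}{1+\sqrt{1+t^2(1-v^2\cos^2\theta)}},\]
which solves
\begin{equation}\label{loop}
2\mathsf u+t\,(\mathsf u^2+v^2\cos^2\theta-1)=0.
\end{equation}
By the implicit function theorem, the equation $\overline{\mathsf u^2}+\frac12v^2=1$ has a solution $v=\mathsf v(t)$ with $\mathsf v(0)=\sqrt2$, smooth in a neighbourhood of an interval $|t|\le t_0$. For this value of $v$, averaging \eqref{loop} gives $\overline{\mathsf u}=0$. We take the absolute constant $t_0\le\frac12$ so small that $|\mathsf u|\le\frac12$ and $1\le\mathsf v\le\sqrt2$, and we set $b_0=(s_0t_0)^2$.

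Now let $t=\beta/s\le t_0$, $v_0=\mathsf v(t)$ and $u_0=\mathsf u(t,v_0,\theta)$, and let $V_0$ be the corresponding profile \eqref{ansatz}. By \eqref{pol} and \eqref{loop},
\[\Phi(V_0)=0,\qquad V_0=O_\nu(1),\qquad|V_0|\le\tfrac32.\]

\medskip
\noindent\emph{Step 3: the linearized profile equation.} Let $G_1(x,\theta)$ and $G_2(x)$ be $O_\nu(\nu^{-j})$, with $\overline{G_1}=0$. We claim that $d\Phi(V_0)V=(G_1,G_2)$ has a solution $V=O_\nu(\nu^{-j})$ of the form \eqref{ansatz}. The equations to be solved are
\begin{align}
2su+\beta\left(2u_0u+2v_0v\cos^2\theta-G_2\right)&=G_1,\label{lin1}\\
2\,\overline{u_0u}+v_0v&=G_2.\label{lin2}
\end{align}
The first one gives
\[u=\frac{G_1+\beta G_2-2\beta v_0v\cos^2\theta}{2s(1+tu_0)}.\]
Substituting in \eqref{lin2} gives a linear equation for $v$, with coefficient
\[v_0\left(1-\overline{\left(\frac{2tu_0\cos^2\theta}{1+tu_0}\right)}\right)\ge\frac23,\]
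since $|tu_0|\le\frac14$. This determines $v$ and then $u$, and both are $O_\nu(\nu^{-j})$. Averaging \eqref{lin1} and using \eqref{lin2} gives $2s\overline u=0$. The claim is proved.

\medskip
\noindent\emph{Step 4: correction to order $q$.} We construct profiles $V_j$ of the form \eqref{ansatz} such that
\begin{equation}\label{ind}
V_j-V_0=O_\nu(\nu^{-1}),\qquad\Phi(\mathcal BV_j)=O_\nu(\nu^{-j-1}).
\end{equation}
For $j=0$ this follows from Step 2 and \eqref{gain}. Given $V_j$, Step 3 provides $V=O_\nu(\nu^{-j-1})$ with $d\Phi(V_0)V=-\Phi(\mathcal BV_j)$. The map $\Phi$ is polynomial of degree $2$ with $O_\nu(1)$ coefficients. Also $\mathcal BV_j-V_0=O_\nu(\nu^{-1})$ and $\mathcal BV-V=O_\nu(\nu^{-j-2})$. Therefore
\[\Phi(\mathcal BV_j+\mathcal BV)=\Phi(\mathcal BV_j)+d\Phi(V_0)V+O_\nu(\nu^{-j-2})=O_\nu(\nu^{-j-2}),\]
and $V_{j+1}=V_j+V$ satisfies \eqref{ind}. We let $W=\mathcal BV_q$. Then $W=O_\nu(1)$, and $|W|\le3$ for $\nu$ large.

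\medskip
\noindent\emph{Step 5: the cut-off.} Fix a smooth $\chi:\RR\to[0,1]$ with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$. Since $b$ is tempered, $\chi(b/\eta)=O_\nu(1)$. Let
\[w=H(\cdot,\lambda\phi),\qquad H=\chi(b/\eta)\,\beta W,\]
extended by zero outside $\Omega$. Then $w$ is smooth, it is supported in the compact set $\{b\ge2\eta\}$, and \eqref{s1} holds. On $\{b>3\eta\}$, \eqref{s2} follows from \eqref{divW}, \eqref{norm} and \eqref{ind}. On $\{b<4\eta\}$ we have $\beta\le2\nu^{-q}$, $w=O_\lambda(\nu^{-q})$ and $b=O_\nu(\eta)$. This gives the second estimate in \eqref{s2}. It also gives the first one, because the derivative of the cut-off only adds a term $O_\lambda(\nu^{1-q})$ to \eqref{divW}.

Finally, let $H_1=\partial_\theta^{-1}H=O_\nu(1)$ and $X=\xi/|\xi|^2$. Then
\[w=\lambda^{-1}\nabla_X\big(H_1(\cdot,\lambda\phi)\big)-\lambda^{-1}(\nabla_XH_1)(\cdot,\lambda\phi),\]
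and an integration by parts gives \eqref{s3}.
\end{proof}

\subsection{Superposition of corrugations.}
The essential point in the next statement is that $\kappa$ depends neither on $m$ nor on the constants in the hypotheses.

\begin{prop}\label{propstage}
Fix compact sets $S\subset\operatorname{int}S'$ in $M$ and numbers $0<c_1<c_2$. There is an integer $\kappa\ge1$, depending only on these and on $g$, such that the following holds for every integer $m\ge1$ and for $\mu$ large. Let $A$ be a smooth section of $E$ with $A=O_\mu(1)$ on $S'$. Let $b$ be $\mu$-tempered and supported in $S$, and assume that
\[c_1\le|A|^2\quad\text{and}\quad|A|^2+b\le c_2\quad\text{on }S.\]
Then there is a smooth TT tensor $w$ supported in $S'$ such that
\[w=O_{\mu^\kappa}\big(\sqrt b+\mu^{-m}\big),\qquad|A+w|^2-|A|^2-b=O_{\mu^\kappa}(\mu^{-m}),\]
and $\left|\int_M\langle w,\Psi\rangle dv_g\right|\le C\mu^{-1}\|\Psi\|_{C^1}$ for all $\Psi$.
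\end{prop}

\begin{proof}
Let $\mathcal S$ be the compact set of those $T\in E_x$, $x\in S$, with $\frac12c_1\le|T|^2\le2c_2$. By Lemma \ref{lempol} there are polarizations with domains $\mathcal U_1,\dots,\mathcal U_I$, and functions $h_i\in C_c^\infty(\mathcal U_i)$, such that $\max_ih_i>0$ on $\mathcal S$. Choose $d>0$ so small that the closed fibrewise $d$-neighbourhood $\mathcal K_i$ of $\operatorname{supp}h_i$ is contained in $\mathcal U_i$ for each $i$. Let $b_0$ be the least of the constants that Lemma \ref{lemstep} associates with the $\mathcal K_i$. Fix an integer $L$ such that
\[c_2/L\le b_0\quad\text{and}\quad3I\sqrt{c_2/L}\le d.\]

We perform $L$ rounds, each of which increases the squared norm by $b/L$. Assume that at the start of a round the current tensor $A'$ is $O_\nu(1)$, where $\nu\ge\mu$ is a fixed power of $\mu$, and that $A'(S)\subset\mathcal S$. Let
\[b_i=\frac bL\,\frac{\Theta(h_i(A'))}{\sum_j\Theta(h_j(A'))},\qquad1\le i\le I,\]
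extended by zero outside $S$. These functions are smooth, their sum is $b/L$, and they are $\nu^2$-tempered by Lemma \ref{lemtemp}. For $i=1,\dots,I$ in turn, we apply Lemma \ref{lemstep} to the current tensor, with the $i$-th polarization, the function $b_i$ and the frequency $\nu^{2^i}$, and we add the resulting corrugation to the current tensor. By the first estimate in \eqref{s1}, the current tensor stays within distance $d$ of $A'$ during the round. It therefore lies in $\mathcal K_i$ wherever $b_i>0$, as Lemma \ref{lemstep} requires.

At the end of the round the frequency is $\nu^{2^{I+1}}$. By \eqref{s2}, after $j\le L$ rounds the squared norm of the current tensor differs from $|A|^2+jb/L$ by at most $C\mu^{-m}$. For $\mu$ large this tensor again maps $S$ into $\mathcal S$, and the next round can start.

Let $\kappa=2^{(I+1)L}$ and let $\hat w$ be the sum of the $IL$ corrugations. It is supported in $S$, it satisfies the three estimates in the statement, and $\dv\hat w=O_{\mu^\kappa}(\mu^{-m})$. Lemma \ref{lemdiv} gives $z=O_{\mu^\kappa}(\mu^{-m})$, supported in $S'$, with $\dv z=\dv\hat w$. We take $w=\hat w-z$.
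\end{proof}

\section{The iteration: proof of Theorem \ref{ThTT}.}\label{seciter}

We apply Lemma \ref{lemzero} with $\gamma<\sqrt a-|A|$ and $\int_M\gamma\,dv_g\le\ve/2$. It then suffices to prove Theorem \ref{ThTT} for a nowhere vanishing section $A_0$ with $|A_0|^2<a$. We fix $A_0$ and $a$.

For $l\ge1$ let $\kappa_l$ be the exponent given by Proposition \ref{propstage} for
\[S=S_{l+1},\qquad S'=S_{l+2},\qquad c_1=\tfrac14\min_{S_{l+1}}|A_0|^2,\qquad c_2=\max_{S_{l+1}}a.\]
The proposition remains true if $\kappa$ is increased, so we may assume that $(\kappa_l)_l$ is nondecreasing. We let
\begin{equation}\label{param}
p_l=4l\kappa_{l+1}+4,\qquad m_l=12\kappa_lp_l,\qquad r_l=2m_l+2.
\end{equation}
The \emph{defect} of a TT tensor $\sigma$ is $D=a-|A_0+\sigma|^2$. A pair $(\sigma,\mu)$ is \emph{$l$-admissible} if $\mu\ge2$, if $\sigma$ is a smooth TT tensor supported in $S_{l+2}$, and if on $S_{l+2}$
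\begin{equation}\label{adm}
\|\sigma\|_{C^{r_l}}\le\mu^{r_l/2},\quad|A_0+\sigma|^2\ge\left(\tfrac12+\tfrac1\mu\right)|A_0|^2,\quad D\ge\mu^{-2p_l},\quad|\nabla D|\le\mu D.
\end{equation}

\begin{lemma}\label{lemiter}
For each $l$ there is a number $\mu_l^*$ with the following property. Let $(\sigma,\mu)$ be $l$-admissible, with defect $D$ and with $\mu\ge\mu_l^*$, and let $\mu'=\mu^{8\kappa_l}$. Then there is a TT tensor $w$ such that $(\sigma+w,\mu')$ is $l$-admissible, such that its defect $D'$ satisfies
\begin{equation}\label{i1}
D'\le2a\,(\mu')^{-p_l}\quad\text{on }S_l,
\end{equation}
and such that
\begin{equation}\label{i2}
w=O_{\mu^{2\kappa_l}}\big(\sqrt D\big),\qquad\left|\int_M\langle w,\Psi\rangle dv_g\right|\le\mu^{-1}\|\Psi\|_{C^1}\ \text{ for all }\Psi.
\end{equation}
The constants in \eqref{i2} depend on $l$ but not on $(\sigma,\mu)$.
\end{lemma}

\begin{proof}
We drop the index $l$ from $\kappa,p,m,r$ and write $A=A_0+\sigma$. Unless otherwise stated, estimates hold on $S_{l+2}$ and for $\mu$ large, and constants do not depend on $(\sigma,\mu)$.

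We first regularize $\sigma$. Using a fixed partition of unity and local trivializations of $E$, we convolve $\sigma$ at scale $\mu^{-1}$ with a compactly supported smooth kernel of integral $1$ whose moments of orders $1,\dots,r$ vanish. The resulting section $\tilde\sigma$ satisfies
\[\|\tilde\sigma\|_{C^k}\le C_k\mu^k\|\sigma\|_{C^0}\ \text{ for all }k,\qquad\|\tilde\sigma-\sigma\|_{C^1}\le C\mu^{1-r}\|\sigma\|_{C^r}.\]
Let $\tilde A=A_0+\tilde\sigma$ and $\tilde D=a-|\tilde A|^2$. Since $|\sigma|\le2\sqrt a$, \eqref{param} and \eqref{adm} give
\begin{equation}\label{moll}
\tilde A=O_\mu(1),\qquad\|\tilde A-A\|_{C^1}\le C\mu^{-m},\qquad\|\tilde D-D\|_{C^1}\le C\mu^{1-m}.
\end{equation}
In particular $\frac12D\le\tilde D\le2D$ and $|\nabla\tilde D|\le3\mu\tilde D$.

Let $x\in S_{l+1}$. The ball of radius $\mu^{-2}$ centred at $x$ lies in $S_{l+2}$, and $\tilde D\le2\tilde D(x)$ in this ball. For $j>\max(k,2p)$, the interpolation inequality in the ball gives
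\[\mu^{-2k}|\nabla^k\tilde D(x)|\le C\left(\tilde D(x)+\mu^{-2j}\|\tilde D\|_{C^j}\right)\le C\left(\tilde D(x)+\mu^{-j}\right)\le C\tilde D(x).\]
So $\tilde D$ is $\mu^2$-tempered on $S_{l+1}$.

Fix a smooth function $h$, equal to $1$ on $S_l$ and supported in $S_{l+1}$, and let $\zeta=\Theta(h)/(\Theta(h)+\Theta(1-h))$. By Lemma \ref{lemtemp}, $\zeta$ and $1-\zeta$ are $\mu$-tempered. We let
\[\delta=(\mu')^{-p},\qquad b=(1-\delta)\,\zeta\tilde D.\]
Then $b$ is $\mu^2$-tempered and supported in $S_{l+1}$, where $|\tilde A|^2\ge c_1$ and $|\tilde A|^2+b\le a\le c_2$. We apply Proposition \ref{propstage} to $\tilde A$ and $b$, with $\mu^2$ in place of $\mu$. It gives a TT tensor $w$ supported in $S_{l+2}$. Since $b\le2D$ and $\mu^{-m}\le\sqrt D$, this tensor satisfies \eqref{i2}.

The new defect is
\[D'=D-b-\left(|\tilde A+w|^2-|\tilde A|^2-b\right)-2\langle A-\tilde A,w\rangle.\]
By Proposition \ref{propstage} and \eqref{moll} we can write it as
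\[D'=\omega D+\mathcal E,\qquad\omega=1-\zeta+\delta\zeta\in[\delta,1],\qquad\|\mathcal E\|_{C^1}\le C\mu^{2\kappa-m}.\]
Now $\omega D\ge\mu^{-8\kappa p-2p}$, while $m\ge2\kappa+8\kappa p+2p+2$ by \eqref{param}. Hence
\begin{equation}\label{err}
|\mathcal E|+|\nabla\mathcal E|\le C\mu^{-2}\omega D,\qquad\tfrac12\omega D\le D'\le2\omega D.
\end{equation}
On $S_l$ we have $\omega=\delta$, which proves \eqref{i1}.

It remains to check the four conditions \eqref{adm} for $(\sigma+w,\mu')$. First,
\[\|\sigma+w\|_{C^r}\le\mu^{r/2}+C\mu^{2\kappa r}\le(\mu')^{r/2}.\]
Second, $D'\le D+C\mu^{-2}$ by \eqref{err}, and $|A_0|$ is bounded from below on $S_{l+2}$, so
\[|A+w|^2\ge|A|^2-C\mu^{-2}\ge\left(\tfrac12+\tfrac1{\mu'}\right)|A_0|^2.\]
Third, $D'\ge\frac12(\mu')^{-p}\mu^{-2p}\ge(\mu')^{-2p}$. Finally, since $1-\zeta$ is tempered and $\delta$ is a fixed power of $\mu$,
\[|\nabla\omega|\le C\mu(1-\zeta+\delta)\le2C\mu\,\omega.\]
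With \eqref{adm} and \eqref{err} this gives $|\nabla D'|\le C\mu D'\le\mu'D'$.
\end{proof}

We can now conclude. The pair $(\sigma_0,\mu_0)=(0,\mu_0)$ is $1$-admissible for all large $\mu_0$, and we take $\mu_0\ge\mu_1^*$. We define a sequence of pairs $(\sigma_j,\mu_j)$, with $\sigma_{j+1}=\sigma_j+w_j$, by repeated applications of Lemma \ref{lemiter}. The level $l$ is raised from time to time, as follows.

Suppose that from some index $j_0$ on we kept applying the lemma at the same level $l$. Then $\mu_j\to\infty$. Since the constants in \eqref{i2} do not depend on $j$, for every fixed $k\ge1$ we would have
\[\|\sigma_j\|_{C^k}\le\|\sigma_{j_0}\|_{C^k}+C_k\sum_{j_0\le i<j}\mu_i^{2\kappa_lk}=O\big(\mu_j^{k/4}\big).\]
We use this with $k=r_{l+1}$. Since $p_{l+1}\ge p_l$ and $\sigma_j=0$ outside $S_{l+2}$, the pair $(\sigma_j,\mu_j)$ is $(l+1)$-admissible, with $\mu_j\ge\mu_{l+1}^*$, for all large $j$. We pass to level $l+1$ at the first such index $j>j_0$. In this way each level is used at least once and only finitely many times.

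Let $(\sigma_j,\mu_j)$ be a pair produced at level $l$. Its defect satisfies \eqref{i1}, and the next increment $w_j$ is constructed at level $l$ or $l+1$. By \eqref{i2} and \eqref{param},
\[\|w_j\|_{C^l(S_l)}\le C_l\,\mu_j^{2l\kappa_{l+1}-p_l/2}=C_l\,\mu_j^{-2},\]
where $C_l$ depends only on $l$. We may assume from the start that $\mu_l^*\ge C_l$. Then $\|w_j\|_{C^l(S_l)}\le\mu_j^{-1}$. Since $\mu_{j+1}\ge\mu_j^8$ and $l\to\infty$ as $j\to\infty$, the sequence $(\sigma_j)_j$ converges in $C^\infty_{loc}(M)$ to a smooth TT tensor $\sigma$. The defects are positive and tend to $0$ locally uniformly by \eqref{i1}, so $|A_0+\sigma|^2=a$. Finally, \eqref{i2} gives
\[\left|\int_M\langle\sigma,\Psi\rangle dv_g\right|\le\sum_j\mu_j^{-1}\|\Psi\|_{C^1}\le2\mu_0^{-1}\|\Psi\|_{C^1}\]
for every compactly supported $\Psi$. Taking $\mu_0\ge4/\ve$ completes the proof of Theorem \ref{ThTT}.

\section{Solutions of \eqref{C}: proofs of Theorems \ref{Th1} and \ref{Th2}.}\label{secfinal}

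In the first two subsections $M$ is closed. We let $\mathcal A$ be the affine space of $L^2$ sections $A$ of $E$ such that $\dv A=Y$ in the sense of distributions. Integrals are taken over $M$ with respect to $dv_g$.

\subsection{At and above the critical value.}
Let $A\in\mathcal A$, let $X\in H^1$, and let $N$ be measurable and bounded between two positive constants. Since $\int\langle A,\Lg X\rangle=-2\int Y(X)$, we have
\begin{equation}\label{ident}
\int\left(NF+2Y(X)+\frac{|\Lg X|^2}{4N}\right)=\int N\left(F-|A|^2\right)+\int N\left|A-\frac{\Lg X}{2N}\right|^2.
\end{equation}
If $\int Y(X)\ne0$ for some conformal Killing field $X$, the multiples of $X$ show that $\Lambda_\star=-\infty$. Otherwise $\dv\Lg X=Y$ has a smooth solution, so $\mathcal A$ contains a smooth section $A$, and \eqref{ident} gives $2\Lambda_\star\ge\min_M(F-|A|^2)>-\infty$.

If $A$ solves \eqref{red}, then \eqref{ident} gives $\Lambda_\star\ge\Lambda$. So there is no solution for $\Lambda>\Lambda_\star$.

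Assume that the infimum in \eqref{star} is attained at $(N,X)$, and let $A_\star=\Lg X/(2N)$. The Euler--Lagrange equations in $X$ and in $N$ are $\dv A_\star=Y$ and $|A_\star|^2=F-2\Lambda_\star$. Thus $A_\star$ solves \eqref{red} for $\Lambda=\Lambda_\star$. For any solution $A$ with $\Lambda=\Lambda_\star$, \eqref{ident} gives $\int N|A-A_\star|^2=0$. This proves uniqueness.

\subsection{Below the critical value.}
Let $\Lambda<\Lambda_\star$ and $a=F-2\Lambda$. A \emph{strict subsolution} is a smooth $A\in\mathcal A$ with $|A|^2<a$.

\begin{lemma}\label{lemdual}
There are $\ve>0$ and $A\in\mathcal A$ such that $|A|^2\le a-\ve$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\Lambda<\Lambda'<\Lambda_\star$ and $a'=F-2\Lambda'$. Consider the nonempty convex set
\[\mathcal C=\left\{u\in L^1(M):\ u\ge|A|^2\text{ almost everywhere, for some }A\in\mathcal A\right\}.\]
It is closed in $L^1$. Indeed, if $u_j\ge|A_j|^2$ and $u_j\to u$, a subsequence of $(A_j)_j$ converges weakly in $L^2$ to some $A\in\mathcal A$, and $\int\chi|A|^2\le\int\chi u$ for every bounded $\chi\ge0$.

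We have to show that $a'\in\mathcal C$. If not, the Hahn--Banach theorem gives $N\in L^\infty$ such that $\int Na'<\inf_{u\in\mathcal C}\int Nu$. As $\mathcal C$ is stable under the addition of nonnegative functions, $N\ge0$. Adding a small positive constant to $N$ preserves the strict inequality, so we may assume that $N\ge c>0$. Since $Y$ is orthogonal to the conformal Killing fields, the Lax--Milgram theorem gives $X\in H^1$ such that $A=\Lg X/(2N)$ belongs to $\mathcal A$. By \eqref{ident},
\[\int\left(NF+2Y(X)+\frac{|\Lg X|^2}{4N}\right)-2\Lambda'\int N=\int N\left(a'-|A|^2\right)<0.\]
We approximate $X$ in $H^1$ by smooth fields, and $N$ almost everywhere by smooth functions with values in $[c,\|N\|_\infty]$. This gives $\Lambda_\star<\Lambda'$, a contradiction.
\end{proof}

\begin{lemma}\label{lemsmooth}
Every $A\in\mathcal A$ such that $|A|^2\le a-\ve$ for some $\ve>0$ is a limit in $L^2$ of strict subsolutions.
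\end{lemma}

\begin{proof}
We mollify $A$ at scale $\delta$, with a nonnegative kernel, in orthonormal local trivializations of $E$, and patch the results with a partition of unity. This gives smooth sections $A_\delta$ with $|A_\delta|^2\le a-\ve/2$ for small $\delta$. Fix $n<p<\infty$. Then $A_\delta\to A$ in $L^p$, and $\dv A_\delta\to Y$ in $L^p$ by Friedrichs' lemma. The smooth form $Y-\dv A_\delta$ is orthogonal to the conformal Killing fields. So it equals $\dv\Lg X_\delta$, where $X_\delta$ is smooth and tends to $0$ in $W^{2,p}$, hence in $C^1$. For small $\delta$, $A_\delta+\Lg X_\delta$ is a strict subsolution.
\end{proof}

By these two lemmas there is a strict subsolution $A_1$. Let $\mathcal Z$ be the weak-$*$ closure of the set of smooth solutions of \eqref{red}. These solutions are uniformly bounded, so Theorem \ref{ThTT} shows that $\mathcal Z$ contains every strict subsolution. Let now $A\in\mathcal A$ satisfy $|A|^2\le a$. For $0<t<1$, Lemma \ref{lemsmooth} applies to $(1-t)A+tA_1$, which therefore belongs to $\mathcal Z$. Letting $t\to0$ gives $A\in\mathcal Z$. Conversely, the set $\{A\in\mathcal A:|A|^2\le a\}$ is weak-$*$ closed and contains the solutions. Hence it equals $\mathcal Z$.

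The isometry group of $(M,g)$ is compact. If the solutions were contained in finitely many orbits, they would form a relatively compact subset of $C^0$, and every element of $\mathcal Z$ would satisfy $|A|^2=a$. This fails for $A_1$. Theorem \ref{Th1} is proved.

\subsection{Constant mean curvature.}
Let $M$ be arbitrary, $\tau$ constant, $\rho=0$ and $J=0$. Then \eqref{red} says that $A$ is a TT tensor with
\[|A|^2=R(g)+\frac{n-1}{n}\tau^2-2\Lambda,\]
and the umbilic points are the zeros of $A$. So \eqref{point} is necessary. If \eqref{point} holds, Theorem \ref{ThTT}, applied to the zero section, provides such a tensor, and the spacetime is a globally hyperbolic development of $(M,g,A+\frac\tau ng)$. The two particular cases in Theorem \ref{Th2} follow by taking $\tau$ large, and by taking $\tau=\Lambda=0$.

\subsection{A complete manifold which is not a vacuum hypersurface.}
Let $M=\RR\times(\RR/2\pi\mathbb Z)^{n-1}$, with coordinates $(r,x,y,z)$, where $z$ has $n-3$ components. Let $\chi\in C_c^\infty((0,1))$ be nonzero, with $|\chi|,|\chi'|,|\chi''|\le\frac1{10}$. We define
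\[g=e^{2q}dr^2+e^{2r}dx^2+e^{2r-2q}dy^2+|dz|^2,\qquad q(r,x)=\sum_{j\ge1}\chi(r+j)\sin(3^jx).\]
This metric is complete because $q$ is bounded. Its volume element is $e^{2r}dr\,dx\,dy\,dz$, and the warped product formula gives
\[R(g)=-2e^{-2r}q_x^2-2e^{-2q}\left(2(1-q_r)^2+1-q_r-q_{rr}\right)<-2e^{-2r}q_x^2.\]
Therefore $R(g)<0$ and
\begin{equation}\label{infinite}
\int_{\{r<0\}}\sqrt{-R(g)}\,dv_g\ge c\sum_{j\ge1}e^{-j}3^j=+\infty.
\end{equation}

Assume that $(M,g)$ is isometrically immersed in a Ricci-flat Lorentzian manifold of dimension $n+1$. The Gauss equation reads $\tau^2-|K|^2=-R(g)>0$. So the mean curvature vector vanishes nowhere, and we can choose the unit normal globally so that $\tau>0$. Then $|K|\le\tau$ and $\tau\ge\sqrt{-R(g)}$. By the Codazzi equation, $P=\tau g-K$ is divergence-free.

Let $X=s(r)\partial_r$, with $s\in C_c^\infty(\RR)$. We use the orthonormal frame obtained by normalizing the coordinate fields, the indices $1,2,3$ corresponding to $r,x,y$. In this frame the symmetric part of $\nabla X$ is diagonal, with entries $s'+sq_r$, $s$, $s(1-q_r)$, $0,\dots,0$. Hence
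\begin{equation}\label{test}
\int_M\Big(s'P_{11}+s\big[P_{22}+P_{33}+q_r(P_{11}-P_{33})\big]\Big)dv_g=0.
\end{equation}
Since $|K|\le\tau$ we have $P_{11}\ge0$, and the bracket is at least $\big(2-\sqrt2-\frac{\sqrt2}{10}\big)\tau\ge\frac13\tau$. For $T>0$ we choose $s$ nondecreasing on $(-\infty,0]$, equal to $1$ on $[-T,0]$, and independent of $T$ on $[0,\infty)$. Then \eqref{test} bounds $\int_{\{-T<r<0\}}\tau\,dv_g$ independently of $T$. This contradicts \eqref{infinite}, and the proof of Theorem \ref{Th2} is complete.

\end{document}
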